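\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ex}{Ex}

\begin{document}
\title[Abundance for pairs twisted by a foliation]{Abundance for pairs\\ twisted by an arbitrary foliation}
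\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a projective klt pair with $K_X+\Delta$ pseudoeffective. It is now known that $K_X+\Delta$ has a good model. We prove the same for $(1-t)(K_X+\Delta)+t(K_\F+\Delta_\F)$, where $\F$ is any foliation on $X$, $\Delta_\F$ is the non-invariant part of $\Delta$, and $t\geq0$ is below the log canonical threshold of this interpolation. For a log canonical foliated pair this means all $t\in[0,1)$. There is no assumption on the dimension, the rank, bigness or algebraic integrability. The statement fails for $t=1$, for log canonical pairs, and when $K_X+\Delta$ is not pseudoeffective.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\Delta)$ be a complex projective log canonical pair such that $K_X+\Delta$ is pseudoeffective. Lazi\'c showed in \cite[Theorem A]{Laz19} that $K_X+\Delta$ has a good model when $X$ is uniruled but not rationally connected, provided that good models exist in lower dimensions. Both the condition on $X$ and the inductive hypothesis have since been removed by OpenAI \cite{OAI26a}, and Hu, Ji and Liu have given a shorter proof \cite{HJL26}. To go further, one has to enlarge the class of divisors. One possibility is to add a nef divisor to $K_X+\Delta$. This is the Generalised Abundance Conjecture of \cite{LP20}, proved in \cite{OAI26b}, and it gives semiampleness up to numerical equivalence.

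This paper shows that, for klt pairs, the same hypothesis on $K_X+\Delta$ gives good models along a whole segment of divisors for each foliation $\F$ on $X$. Let $\Delta_\F$ be the part of $\Delta$ whose components are not $\F$-invariant, assume that $K_\F+\Delta_\F$ is $\R$-Cartier, and set
$$K_t=(1-t)(K_X+\Delta)+t(K_\F+\Delta_\F),\qquad 0\leq t\leq1.$$
These are canonical divisors of \emph{adjoint foliated structures} in the sense of \cite{CHL24}. Let $t_\F$ be the largest $t\in[0,1]$ for which this structure is log canonical; see Section \ref{sec:prelim}. If $(X,\Delta)$ is klt, then $t_\F>0$ for every foliation, and $t_\F=1$ exactly when $(\F,\Delta_\F)$ is log canonical.

Our main result is as follows.

\begin{thmA}\label{thm:main}
Let $(X,\Delta)$ be a projective klt pair such that $K_X+\Delta$ is pseudoeffective, and let $\F$ be a foliation on $X$ such that $K_\F+\Delta_\F$ is $\R$-Cartier. Then $K_t$ has a good model for every real number $0\leq t<t_\F$. In particular, for such $t$, if $K_t$ is nef, then it is semiample.
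\end{thmA}

The case $t=0$ is the good model theorem of \cite{OAI26a,HJL26} for klt pairs, which we use in the proof. On manifolds we obtain:

\begin{corA}\label{cor:smooth}
Let $X$ be a smooth projective variety which is not uniruled, and let $\F$ be a foliation on $X$ with log canonical singularities. Then $K_X+\lambda K_\F$ has a good model for every real number $\lambda\geq0$. For all integers $a>0$ and $b\geq0$, the ring $\bigoplus_{m\geq0}H^0\big(X,m(aK_X+bK_\F)\big)$ is finitely generated.
\end{corA}

The divisors $K_t$ were studied on surfaces in \cite{PS19,SS23}, one reason being that abundance and finite generation fail for $K_\F$ itself \cite{McQ08}. The closest results in higher dimensions are the following. Good models exist when $\F$ is algebraically integrable and either $K_t$ or the boundary is big \cite{CHL25}. They also exist when $\F$ has corank one, $\dim X=3$ and the boundary is big \cite{MV26}. These results do not need $K_X+\Delta$ to be pseudoeffective. Theorem \ref{thm:main} does, but it needs no bigness and no assumption on the leaves, the rank or the dimension.

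The plan of the proof is to turn a multiple of $K_t$ into an ordinary adjoint divisor. Write $D=K_t/(1-t)$. We look for an effective divisor $\Gamma\sim_\R 2D-K_X$ which is klt once the negative part of $2D$ has been removed. There are two difficulties.

The first is to bound the singularities which the numerical class forces on $\Gamma$. Campana and P\u{a}un \cite{CP19} proved that $K_\F$ is pseudoeffective when $K_X$ is. We need a bound on its negative part, and this is Theorem \ref{thm:negative}. As in \cite{Eno88,Gue16}, we apply Bochner's formula to solutions of Monge--Amp\`ere equations. Here the relevant class is only big, and the special Fujita approximations of Trusiani \cite{Tru26} supply a substitute for the maximum principle. An iteration then transfers the bound to $D-K_X$.

The second difficulty is to find any effective divisor in the class. This reduces to nonvanishing for a pseudoeffective divisor on a Calabi--Yau pair. For nef divisors it follows from \cite{OAI26b}, but our divisor need not be nef, so in Section \ref{sec:CY} we adapt the jet argument of \cite{OAI26a,HJL26}. The foliation is then used to pass from numerical to linear equivalence.

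Theorem \ref{thm:main} is proved in Section \ref{sec:proofs}. In Section \ref{sec:examples} we show that one cannot allow $t=t_\F$, replace klt by log canonical, or assume only that $K_t$ is pseudoeffective.

\section{Preliminaries}\label{sec:prelim}

Varieties are projective and defined over $\C$, and they are normal unless they occur as subvarieties. A \emph{fibration} is a surjective morphism with connected fibres. Divisors and boundaries have real coefficients unless we say otherwise. For pairs we follow \cite{KM98}. We write $\Ex(p)$ for the reduced exceptional divisor of a birational morphism $p$. If $E$ is a prime divisor over $X$ and $D$ is $\R$-Cartier on $X$, then $\ord_ED$ is the coefficient of $E$ in the pullback of $D$.

If $X$ is klt, then $a_X(E)$ is the log discrepancy of $E$. For each $\R$-Cartier divisor $G$ on a birational model of $X$ and each resolution $Y$ of $X$, there is a constant $c$ with $\ord_EG\leq c\,a_X(E)$ and $a_Y(E)\leq c\,a_X(E)$ for all $E$.

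\subsection*{Negative parts}

For a pseudoeffective $\R$-Cartier divisor $D$ we use Nakayama's functions $\sigma_E(D)$, computed on a resolution containing $E$, the decomposition $D=P_\sigma(D)+N_\sigma(D)$, and the numerical dimension $\nu(D)=\kappa_\sigma(D)$. The following properties are standard; see \cite[Chapters III and V]{Nak04}.
\begin{enumerate}[\normalfont (a)]
\item The function $\sigma_E$ is convex, homogeneous and lower semicontinuous on the pseudoeffective cone. It vanishes on nef classes, and $\sigma_E(G)\leq\ord_EG$ for $G\geq0$. If $D$ is big, then $\sigma_E(D)$ is the infimum of $\ord_EG$ over $0\leq G\sim_\R D$.
\item If $0\leq N\leq N_\sigma(D)$ on a $\Q$-factorial variety, then $\sigma_E(D-N)=\sigma_E(D)-\ord_EN$. If $p$ is birational and $G\geq0$ is $p$-exceptional, then $\sigma_E(p^*D+G)=\sigma_E(D)+\ord_EG$.
\item Set $\pi_E(D)=\ord_ED-\sigma_E(D)$. By (a) and (b), if $D'$ is pseudoeffective on a resolution $p\colon Y\to X$ and $p_*D'\leq D$, then $\pi_E(D')\leq\pi_E(D)$.
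\item We have $\nu(D)=0$ if and only if $D\equiv N_\sigma(D)$ on a resolution.
\end{enumerate}

By \cite{AK00}, every fibration has a higher birational model $g\colon W\to Z$ which is equidimensional, with $W$ $\Q$-factorial and $Z$ smooth. We call such a fibration \emph{prepared}. The next lemma is a variant of results in \cite[\S III.5]{Nak04}.

\begin{lem}\label{lem:fibration}
Let $g\colon W\to Z$ be a prepared fibration with very general fibre $U$, and let $R\geq0$ be a divisor on $W$ with $\nu(R|_U)=0$. Let $C$ be a pseudoeffective divisor whose horizontal components lie in $\Supp R$. Let $C_Z$ be the largest divisor on $Z$ such that $g^*C_Z$ is at most the vertical part of $C$. Then $0\leq C-g^*C_Z\leq N_\sigma(C)$, and $C_Z$ is pseudoeffective.
\end{lem}

\begin{proof}
Set $N=C-g^*C_Z$, and write $N-N_\sigma(C)=Q^+-Q^-$ with $Q^\pm\geq0$ having no common components. Then $P_\sigma(C)=g^*C_Z+Q^+-Q^-$. The class of $P_\sigma(C)|_U$ is a limit of movable classes, so
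$$Q^+|_U=N_\sigma(Q^+|_U)\leq Q^-|_U.$$
Thus $Q^+$ is vertical. Then $-Q^-|_U$ is pseudoeffective, so $Q^-$ is vertical too, and $N\geq0$.

By the choice of $C_Z$, the support of $Q^+$ misses some component of the preimage of each prime divisor on $Z$. If $Q^+\neq0$, then by Zariski's lemma some component of $Q^+$ is covered by $g$-contracted curves on which $Q^+$, and hence $P_\sigma(C)$, is negative. This is impossible. Therefore $N\leq N_\sigma(C)$, so $g^*C_Z$ and $C_Z$ are pseudoeffective.
\end{proof}

\begin{lem}\label{lem:approx}
Let $C$ be a divisor on a $\Q$-factorial klt variety $X$. Assume that there are a birational morphism $p\colon W\to X$ and a prepared fibration $g\colon W\to Z$ such that $p^*C\sim_\R g^*C_Z+N$, where $C_Z$ is big and $0\leq N\leq N_\sigma(p^*C)$. Then for each $\delta>0$ there is $0\leq G\sim_\R C$ such that
$$\ord_EG\leq\sigma_E(C)+\delta a_X(E)\quad\text{for all prime divisors $E$ over $X$}.$$
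In particular, this holds if $C$ is big.
\end{lem}

\begin{proof}
Since $\sigma_E(C)=\sigma_E(g^*C_Z)+\ord_EN$, it suffices to treat $g^*C_Z$, and we may replace $W$ by a resolution. Write $C_Z\sim_\R H+G_0$ with $H$ ample and $G_0\geq0$. Given a large integer $l$, choose a $\Q$-divisor $C'$ such that $C'-(1-\frac1l)C_Z$ and $H'=(1-\frac1l)C_Z+\frac1lH-C'$ are ample.

Let $\mathfrak a_m$ be the base ideal of $|mg^*C'|$. By \cite[Theorem III.5.16]{Nak04}, applied on higher models, the asymptotic order of $\mathfrak a_\bullet$ along any $E$ is at most $\sigma_E(g^*C')\leq\sigma_E(g^*C_Z)$. For $m$ sufficiently divisible, the asymptotic multiplier ideal $\mathfrak b=\mathcal J(\|lg^*C'\|)$ equals $\mathcal J(\mathfrak a_m^{l/m})$. The definition of multiplier ideals and subadditivity \cite[\S11.2]{Laz04} give, for all $E$,
$$\tfrac lm\ord_E\mathfrak a_m-a_W(E)\leq\ord_E\mathfrak b\leq l\,\sigma_E(g^*C_Z).$$
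Take general members $G_1,\dots,G_l\in|mg^*C'|$ and a general divisor $0\leq H''\sim_\R g^*H'$ with coefficients at most $1/l$. Then
$$\tfrac1{lm}(G_1+\dots+G_l)+\tfrac1lg^*G_0+H''\sim_\R g^*C_Z.$$
By Bertini's theorem on a log resolution of $\mathfrak a_m$, the order of this divisor along every $E$ is at most $\sigma_E(g^*C_Z)+\frac cla_W(E)$, with $c$ independent of $l$ and $E$.
\end{proof}

\subsection*{Good models}

A birational contraction $\varphi\colon X\dashrightarrow X'$ is a \emph{good model} of an $\R$-Cartier divisor $D$ if $\varphi_*D$ is $\R$-Cartier and semiample and, on a common resolution, $p^*D=q^*\varphi_*D+G$, where $G\geq0$ is $q$-exceptional and contains every divisor contracted by $\varphi$. By the negativity lemma, a nef divisor with a good model is semiample.

\begin{thm}[{\cite{OAI26a}, \cite[Theorem 1.1]{HJL26}}]\label{thm:good}
If $(X,\Delta)$ is a log canonical pair and $K_X+\Delta$ is pseudoeffective, then $K_X+\Delta$ has a good model.
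\end{thm}

If $(X,\Delta)$ is $\Q$-factorial and klt, then the model can be taken $\Q$-factorial, and it contracts exactly the components of $N_\sigma(K_X+\Delta)$.

\subsection*{Foliations}

A foliation is a saturated subsheaf $\F\subseteq T_X$ which is closed under the Lie bracket, and $\OO_X(-K_\F)\simeq\det\F$. It induces a foliation $\F_Y$ on each resolution $p\colon Y\to X$, and we choose canonical divisors compatibly. For a prime divisor $E$ on $Y$, let $\iota(E)=0$ if $E$ is $\F_Y$-invariant, and $\iota(E)=1$ otherwise. The log discrepancy of $E$ with respect to $K_t$ is
$$a_t(E)=(1-t)(1+\mult_EK_Y)+t\big(\iota(E)+\mult_EK_{\F_Y}\big)-\ord_EK_t,$$
and $t_\F=\max\{t\in[0,1]\mid a_t(E)\geq0\text{ for all }E\}$. If $X$ is $\Q$-factorial, we also set $a_\F(E)=\iota(E)+\mult_EK_{\F_Y}-\ord_EK_\F$.

Suppose that $(X,\Delta)$ is klt and that $\F$ has rank $r$. On a fixed resolution $Y$, the image of $\Omega_Y^r\to\OO_Y(K_{\F_Y})$ defines a nonzero ideal, and minus its order bounds the discrepancies of $\F_Y$ from below. Hence $a_1\geq-c\,a_0$ for some constant $c$, and $t_\F>0$.

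\begin{thm}[{\cite{CP19}}]\label{thm:CP}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair with $K_X+\Delta$ pseudoeffective. Then $K_\F+\Delta_\F$ is pseudoeffective for every foliation $\F$ on $X$.
\end{thm}

For a log smooth pair with rational boundary, $K_\F+\Delta_\F$ is the determinant of a quotient of the orbifold cotangent bundle, so this is \cite[Theorem 1.3]{CP19}. The general case follows by passing to a log resolution and approximating the coefficients from above.

\section{The negative part of a foliation}\label{sec:negative}

In this section we prove the following refinement of Theorem \ref{thm:CP}.

\begin{thm}\label{thm:negative}
Let $(Y,\Gamma)$ be a log smooth klt pair such that $K_Y+\Gamma$ is pseudoeffective, and let $\F$ be a foliation on $Y$. Then for every prime divisor $E$ on $Y$,
$$\sigma_E(K_\F+\Gamma)\leq\sigma_E(K_Y+\Gamma)+1-\iota(E).$$
\end{thm}

\begin{proof}
Let $n=\dim Y$, and let $q$ be the corank of $\F$; we may assume that $q\geq1$. By lower semicontinuity we may assume that $\Gamma$ is rational. Set $N=K_\F-K_Y$. The foliation is defined by a section $\eta$ of $\Omega_Y^q\otimes\OO_Y(N)$ with no zeros in codimension one.

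Fix an ample $\Q$-divisor $A$ and an effective $\Q$-divisor $G\sim_\Q K_Y+\Gamma+A$. The divisor
$$M=N+G+2A\sim_\Q K_\F+\Gamma+3A$$
is big by Theorem \ref{thm:CP}. We will show that
\begin{equation}\label{eq:goal}
\sigma_E(M)\leq\mult_EG+1-\iota(E).
\end{equation}
The theorem follows by taking the infimum over $G$ and letting $A$ tend to zero.

We normalise $dd^c$ so that $dd^c\log|z|^2=[z=0]$, and set $\Ric\mu=-dd^c\log\mu$ for a volume form $\mu$. For an effective divisor $Q$ we choose a smooth form $\theta_Q$ and a function $\ell_Q\leq0$ with $\theta_Q+dd^c\ell_Q=[Q]$. Fix a K\"ahler form $\alpha\in c_1(A)$, a smooth metric on $\OO_Y(N)$ with curvature $\theta_N$, and a volume form $dV$ with $\Ric dV=\alpha+\theta_\Gamma-\theta_G$. Set $\theta=\theta_N+\theta_G+2\alpha\in c_1(M)$, and fix $0<\beta\leq1$ with $\alpha+\beta\theta\geq0$.

\medskip

\emph{Step 1.}
By \cite[Theorem B]{Tru26} and the orthogonality estimate \cite[Theorem 4.1]{BDPP}, there is a sequence of birational morphisms $p\colon W\to Y$ from smooth varieties, with decompositions $p^*M\sim_\Q P+Z$ where $P$ is ample and $Z\geq0$, such that
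\begin{equation}\label{eq:fujita}
P^n\to\vol(M)\quad\text{and}\quad(Z+R)\cdot P^{n-1}\to0,\quad\text{where }R=K_{W/Y}.
\end{equation}
Blowing up further and perturbing $P$, we may assume that each $p$ is a log resolution of $(Y,\Gamma)$. Fix one $W$ and a K\"ahler form $\omega_W$ on it. We omit $p^*$ from the notation.

Let $Q_i$ be the components of $Z+R+G+\Gamma$ on $W$. For $Q\in\{Z,R,G,\Gamma\}$, the function $\ell_Q$ is a nonnegative combination of the $\ell_{Q_i}$ plus a smooth function. Fix a smooth convex function $\gamma$ with $\gamma(x)=x$ for $x\geq0$, which is constant for $x\leq-1$. For a positive integer $j$, define $\ell_Q^j$ by replacing each $\ell_{Q_i}$ by $\gamma(\ell_{Q_i}+j)-j$. Set
$$Q^j=\theta_Q+dd^c\ell_Q^j\quad\text{and}\quad B_j=\bigcup\nolimits_i\{\ell_{Q_i}<-j\}.$$
Outside $B_j$ we have $\ell_Q^j=\ell_Q$ and $Q^j=0$. Everywhere we have $Q^j\geq-\rho$, where $\rho=c_W\mathbf 1_{B_j}\omega_W$ and $c_W$ does not depend on $j$.

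The form $dV_W=e^{-\ell_R}dV$ is a smooth volume form on $W$. By the Aubin--Yau theorem \cite{Yau78} there is a K\"ahler form $\omega=\theta-\theta_Z+dd^cv\in c_1(P)$ such that
$$\omega^n=\exp\big(\beta(v+\ell_Z^j)+\ell_G^j+\ell_R^j-\ell_\Gamma^j\big)\,dV_W.$$
The function $\psi=v+\ell_Z$ descends to a $\theta$-plurisubharmonic function on $Y$, and
\begin{equation}\label{eq:MA}
\omega^n=e^{\beta\psi+\ell_G-\ell_\Gamma}dV\quad\text{outside }B_j.
\end{equation}

The coefficients of $R-\Gamma$ on $W$ are greater than $-1$. So, for fixed $W$, the densities $e^{-\beta v}\omega^n/dV_W$ are bounded in $L^r$ for some $r>1$, and their logarithms are bounded in $L^1$. Jensen's inequality bounds $\sup v$ from above, and then Ko{\l}odziej's estimate \cite{Kol98} bounds $\|v\|_\infty$ independently of $j$. By the Chern--Levine--Nirenberg inequality, the integrals of $\ell_{Q_i}$ against $(\omega+\omega_W)\wedge\omega^{n-1}$ are bounded as well. Hence, for fixed $W$,
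\begin{equation}\label{eq:CLN}
\int_{B_j}(\omega+\omega_W)\wedge\omega^{n-1}\to0\quad\text{as }j\to\infty.
\end{equation}

\medskip

\emph{Step 2.}
We call a constant \emph{uniform} if it depends on neither $W$ nor $j$. Choose a smooth volume form $\mu$ on $Y$ such that $dV\leq\mu\leq e^{-\ell_\Gamma}dV$, with equality on the right on $p(W\setminus B_j)$. By \cite{Yau78,Kol98} there is a K\"ahler form $\alpha'=\alpha+dd^c\chi$ on $Y$ with $(\alpha')^n=c\mu$, where $\|\chi\|_\infty$ and $|\log c|$ are uniformly bounded. Consider the function
$$u=\log|\eta|_\omega^2+\ell_G^j+\chi-v-\ell_Z^j$$
on $W$. We have
$$\Ric\omega^n=\alpha+\beta\theta+\Gamma^j-\beta\omega-\beta Z^j-G^j-R^j\geq-\Xi,$$
where $\Xi=\beta\omega+\beta Z^j+G^j+R^j+3\rho\geq0$. The mean curvature of $\Omega_W^q$ is minus the action of the Ricci form on $q$-forms, so its eigenvalues are at most $\tr_\omega\Xi$. Bochner's formula therefore gives
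$$\tr_\omega dd^c\log|\eta|_\omega^2\geq-\tr_\omega(\Xi+\theta_N)$$
where $\eta\neq0$. Setting $S=(1+\beta)Z^j+R^j+3\rho\geq0$, we obtain
\begin{equation}\label{eq:laplace}
\tr_\omega dd^cu\geq\tr_\omega(\alpha+\alpha')-2n-\tr_\omega S.
\end{equation}

Suppose that $\tr_\omega(\alpha+\alpha')\leq2n+1$ at a point outside $B_j$. Then $\alpha\leq(2n+1)\omega$, so $|\eta|_\omega$ is uniformly bounded at this point. Also $(\alpha')^n\leq(2n+1)^n\omega^n$, so $\psi$ is uniformly bounded from below there by \eqref{eq:MA}. Thus $u\leq c_0$ at this point, for a uniform constant $c_0$. Since $S=0$ outside $B_j$, it follows that $\tr_\omega dd^cu\geq1$ on $\{u>c_0\}\setminus B_j$.

Let $h$ be a smooth nondecreasing function equal to $0$ on $(-\infty,c_0]$ and to $1$ on $[c_0+1,\infty)$. Stokes' theorem gives $\int_Wh(u)\,dd^cu\wedge\omega^{n-1}\leq0$. Together with \eqref{eq:laplace}, this yields
\begin{equation}\label{eq:mass}
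\int_{\{u>c_0+1\}\setminus B_j}\omega^n\leq n(2Z+R)\cdot P^{n-1}+n\int_{B_j}(2\omega+3c_W\omega_W)\wedge\omega^{n-1}.
\end{equation}

\medskip

\emph{Step 3.}
Now let $W$ run through the sequence in Step 1, taking $j$ sufficiently large for each $W$, and index the resulting objects by $k$. Let $\Omega_k\subseteq Y$ be the image of $W\setminus B_j$, and let $\Omega_k'\subseteq\Omega_k$ be the set where $u\leq c_0+1$. By \eqref{eq:fujita}, \eqref{eq:CLN} and \eqref{eq:mass}, after passing to a subsequence we have
$$\sum_k\int_{Y\setminus\Omega_k}dV<\infty,\qquad\sum_k\int_{\Omega_k\setminus\Omega_k'}\omega_k^n<\infty,\qquad\int_{\Omega_k}\omega_k^n\to\vol(M)>0.$$
We may also assume that $\psi_k-\sup\psi_k$ converges in $L^1$ and almost everywhere. By \eqref{eq:MA} and dominated convergence, $\sup\psi_k$ then has a finite limit. So $\psi_k$ converges to a $\theta$-plurisubharmonic function $\psi_\infty$, and the densities in \eqref{eq:MA} have a positive limit almost everywhere. Hence almost every point of $Y$ lies in $\Omega_k'$ for all large $k$. On $\Omega_k'$ we have
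\begin{equation}\label{eq:schwarz}
|\eta|_{\omega_k}^2\,e^{\ell_G-\psi_k}\leq c_1
\end{equation}
for a uniform constant $c_1$.

\medskip

\emph{Step 4.}
Take coordinates near a general point of $E$ such that $E=\{z_1=0\}$, and write $\eta=\sum\eta_Idz_I$. There is an index set $I$ with $\eta_I(0)\neq0$ such that $1\in I$ if $E$ is invariant, and $1\notin I$ otherwise. Let $g_{k,i}$ be the diagonal coefficients of $\omega_k$, and set $f_k=|z_1|^2g_{k,1}+\sum_{i>1}g_{k,i}$. Up to a constant factor, $|\eta_I|^2\leq|\eta|_{\omega_k}^2\prod_{i\in I}g_{k,i}$. Thus \eqref{eq:schwarz} gives
\begin{equation}\label{eq:pointwise}
\big(|z_1|^{2(1-\iota(E))}e^{\ell_G-\psi_k}\big)^{1/q}\leq c_2f_k\quad\text{on }\Omega_k'\text{, near the origin}.
\end{equation}

We claim that for each $\delta>0$ the functions $|z_1|^{2\delta-2}f_k$ are bounded in $L^1$ near the origin. The local potentials $w_k$ of the currents $\theta+dd^c\psi_k\geq p_*\omega_k$ are locally bounded in $L^r$ for every finite $r$. This bounds the integral of $g_{k,1}$. For $i>1$ the weight does not depend on $z_i$, so for a cut-off function $\zeta\geq0$ the integral of $\zeta|z_1|^{2\delta-2}g_{k,i}$ is at most a constant times
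$$\int\frac{\partial^2\zeta}{\partial z_i\partial\bar z_i}\,|z_1|^{2\delta-2}w_k.$$
This is bounded by H\"older's inequality, which proves the claim.

By \eqref{eq:pointwise} and Fatou's lemma, the function
$$|z_1|^{2\delta-2}\big(|z_1|^{2(1-\iota(E))}e^{\ell_G-\psi_\infty}\big)^{1/q}$$
is integrable near the origin for every $\delta>0$. Therefore the generic Lelong number of $\theta+dd^c\psi_\infty$ along $E$ is at most $\mult_EG+1-\iota(E)$. This number is at least $\sigma_E(M)$ by \cite{Bou04}, which proves \eqref{eq:goal}.
\end{proof}

\section{On Calabi--Yau pairs}\label{sec:CY}

A $\Q$-Cartier $\Q$-divisor is \emph{num-effective} if it is numerically equivalent to an effective divisor, which can then be taken rational. We will need:

\begin{thm}\label{thm:CY}
Let $(X,\Delta)$ be a klt pair with rational boundary such that $K_X+\Delta\sim_\Q0$. Then every pseudoeffective $\Q$-Cartier $\Q$-divisor $L$ on $X$ is num-effective.
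\end{thm}

The proof follows the nonvanishing argument for canonical divisors in \cite{OAI26a}, as organised in \cite{HJL26}. The main additional point is to control $L$ on subvarieties of varying birational models; this is Step 5 below.

Suppose that a variety is defined over a countable algebraically closed subfield $k\subseteq\C$. We call a subvariety \emph{moving} if it lies in no proper closed subset defined over $k$. It is then a very general member of a covering family, and pseudoeffective divisors defined over $k$ restrict to pseudoeffective divisors on it.

Let $(Y,\Lambda)$ be a log smooth pair defined over $k$, with $\Lambda$ reduced. Let $V\to Y$ be a morphism from a smooth variety which is generically finite onto a moving subvariety. The logarithmic ramification formula, on a covering family which is generically finite over $Y$, gives
\begin{equation}\label{eq:ram}
K_V\sim K_Y|_V+R_V\quad\text{with}\quad R_V\geq\Lambda|_V-(\Lambda|_V)_{\mathrm{red}}\geq0.
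\end{equation}

For a big semiample $\Q$-divisor $P$ on a variety of dimension $d$, let $\varepsilon(P)$ be its Seshadri constant at a very general point. Let $\tau(P)$ be the supremum of the multiplicities at that point of members of $|P|_\Q$. Then $\varepsilon(P)\leq\vol(P)^{1/d}\leq\tau(P)$, and $P^s\cdot V\geq\varepsilon(P)^s$ for moving subvarieties $V$ of dimension $s$. We use the following three results.

\begin{thm}\label{thm:tools}\leavevmode
\begin{enumerate}[\normalfont (a)]
\item \cite[Proposition 5.5]{HJL26} Let $(W_i,\Sigma_i)$ be pairs of dimension $d\geq2$ with rational boundaries and $K_{W_i}+\Sigma_i\sim_\Q0$. Let $P_i$ be big semiample $\Q$-divisors on $W_i$ such that $\tau(P_i)\to\infty$ and $\varepsilon(P_i)$ is bounded. Then along a subsequence there are numbers $b_i\to\infty$ and covering families whose very general members $V_i\subseteq W_i$ have a fixed dimension $0<s<d$ and bounded degree $P_i^s\cdot V_i$. Moreover, $V_i$ is a component of the intersection of finitely many members of $|P_i|_\Q$, each with multiplicity at least $b_i$ along $V_i$.
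\item \cite[Theorem 4.3]{HJL26} Let $Y$ be smooth of dimension $n\geq2$, let $N$ be a $\Q$-divisor and $S$ a Cartier divisor on $Y$, and let $q,h,l$ be positive integers with $hN$ Cartier. Denote pullbacks to $Y\times Y$ by the indices $1$ and $2$. Let $\xi$ be the tautological class of $\PP(\OO(S_1)\oplus\OO(S_2))$. If $|h(N_1+N_2+q\xi)|$ generates $l$-jets at a general point and $b=\frac l{(n+2)h}$, then for each $y\in Y$ some member of $|2N+qS+bK_Y|_\Q$ has multiplicity at least $b$ at $y$.
\item \cite[Theorem 1.3]{Bir23} Let $V$ be smooth with $K_V$ pseudoeffective, and let $B$ be a pseudoeffective integral divisor such that $K_V+B$ is big. Then $\vol(K_V+B)$ is at least a positive constant depending only on $\dim V$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
We use induction on $n=\dim X$, the case $n\leq1$ being clear. By \cite[Corollary 1.4.3]{BCHM} we may assume that $X$ is $\Q$-factorial and terminal. Fix an ample Cartier divisor $A$ on $X$. We often omit pullbacks from the notation.

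\medskip

\emph{Step 1.}
We first prove the theorem under the following assumption: for every resolution $p\colon Y\to X$, a very general point of $Y$ lies on a curve $C$ with $(p^*L+\Ex(p))\cdot C=0$.

By \cite[Theorem 1.1]{Leh15}, the generic quotient of $Y$ by such curves is a rational fibration on whose very general fibre $p^*L+\Ex(p)$ has numerical dimension zero. Its base has dimension less than $n$, and it can only grow when $Y$ is blown up. As in \cite{GL13}, choose $Y$ so that this dimension is maximal. We obtain a birational morphism $p\colon W\to X$ and a prepared fibration $g\colon W\to Z$, with $\dim Z<n$, such that
$$\nu\big((p^*L+\Ex(p))|_U\big)=0$$
for a very general fibre $U$. We may assume that $\dim Z>0$.

By \cite[Theorem 1.3]{Leh15}, $P_\sigma(p^*L)$ is numerically equivalent to a vertical divisor. So the rational class $p^*L$ is represented by a $\Q$-divisor whose horizontal components lie in $N_\sigma(p^*L)$. Lemma \ref{lem:fibration} gives $p^*L\equiv g^*L_Z+N$, where $N\geq0$ and $L_Z$ is a pseudoeffective $\Q$-divisor.

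Let $F$ be the sum of the prime divisors on $Z$ whose preimage in $W$ is $p$-exceptional. Let $H\geq0$ be very ample on $Z$, and set $G=p_*g^*H$. Apply Theorem \ref{thm:good} to $(X,\Delta+\delta G)$ for small rational $\delta>0$, and then \cite[Theorem 0.2]{Amb05} to the transform of $(X,\Delta)$. This shows that the ample model $Z'$ of $G$ carries a rational klt boundary $\Delta'$ with $K_{Z'}+\Delta'\sim_\Q0$.

Since $\nu(\Ex(p)|_U)=0$, the sections of $mG$ are exactly the sections of $mH$ on $Z\setminus F$. Hence $Z\dashrightarrow Z'$ is birational, and it contracts only components of $F$. By induction, applied on a small $\Q$-factorialisation of $Z'$, the divisor $L_Z+bF$ is num-effective for some $b>0$. Pulling back to $W$ and pushing forward to $X$ shows that $L$ is num-effective.

\medskip

\emph{Step 2.}
Assume that $\Delta\neq0$. We may assume that $L$ is Cartier. Let $s_0\geq0$ be the largest number such that $L+s_0K_X$ is pseudoeffective.

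Given $s>s_0$, choose $u>0$ and $0\leq B\sim_\R L+uA$ such that $B+sK_X$ is not pseudoeffective. For small $\delta>0$, the pair $(X,(1-\delta s)\Delta+\delta B)$ is klt and its adjoint divisor is $\R$-linearly equivalent to $\delta(B+sK_X)$. By \cite{BCHM}, some MMP for it ends with a Mori fibre space $X'\to Z$. The general fibres are Fano. They are $\epsilon$-log canonical with $\epsilon>0$ independent of $s$, because the MMP is crepant for $(X,\Delta)$. Hence they are bounded by \cite{Bir21}.

Thus there are complete intersection curves $C$ in these fibres with $0<-K_{X'}\cdot C\leq c$, where $c$ does not depend on $s$. A general such curve avoids any given subset of codimension two, so it lifts isomorphically to the smooth locus of $X$. There we have
$$s_0\leq\frac{L\cdot C}{-K_X\cdot C}<s.$$
These fractions have bounded denominators, so equality holds on the left when $s$ is close to $s_0$. Therefore $s_0$ is rational, and $L+s_0K_X$ is num-effective by Step 1. So is $L\equiv(L+s_0K_X)+s_0\Delta$.

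\medskip

\emph{Step 3.}
From now on $\Delta=0$, and we assume for contradiction that $L$ is not num-effective. Taking a multiple and subtracting $\lfloor N_\sigma(L)\rfloor$, we may assume that $L$ is an integral Weil divisor with
\begin{equation}\label{eq:floor}
\lfloor N_\sigma(L)\rfloor=0.
\end{equation}
Note that $L$ is not big and that $\nu(L)>0$. Fix a positive integer $r$ such that $rK_X\sim0$ and $S=rL$ is Cartier.

On any resolution $Y$, the divisor $K_Y$ is $\Q$-linearly equivalent to an effective divisor whose support is the whole exceptional divisor. By Step 1 we can therefore choose $Y$, and a field of definition $k$ of all our data, so that $(K_Y+L)\cdot C>0$ for every moving curve $C$ on $Y$.

Let $V$ be a smooth variety of positive dimension, with a morphism to $X$ which is generically finite onto a moving subvariety. Then $\kappa(V)\geq0$ by \eqref{eq:ram}. We claim:
\begin{enumerate}[\normalfont (i)]
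\item if $\dim V<n$, then $K_V+L$ is big;
\item if $G\geq0$ is a $\Q$-divisor on $V$ and $K_V+G+L$ is not big, then $\nu(K_V+G)=0$.
\end{enumerate}
We use induction on $\dim V$, and we may assume that $V$ maps to $Y$. If $\kappa(K_V+G)>0$, then (i), applied to the fibres of the Iitaka fibration of $K_V+G$, shows that $K_V+G+L$ is big. So in (ii) we have $\kappa(K_V+G)=0$, and Theorem \ref{thm:good} for $(V,\delta G)$ gives $\nu(K_V+G)=0$.

Suppose that (i) fails. Then $\nu(K_V)=0$ by (ii). The theorem in dimension less than $n$, applied on a good model of $V$, gives $L+bK_V\equiv G\geq0$ for some $b>0$. By (ii) again, $\nu(K_V+G)=0$. General complete intersection curves on a good model of $(V,\delta G)$ then lift to curves on $V$ on which $K_V+L$ has degree zero. By \eqref{eq:ram} this contradicts the choice of $Y$, and the claim is proved.

\medskip

\emph{Step 4.}
Choose positive rational numbers $u_i\to0$. The divisor $L+u_iA$ has an ample model by \cite{BCHM}, and its volume tends to zero. So there are integers $v_i\to\infty$ such that the Seshadri constant of $N_i=v_i(L+u_iA)$ on its ample model lies in $[1,2]$. Set $q_i=\lfloor v_i/r\rfloor$. Then
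\begin{equation}\label{eq:twice}
2N_i-(N_i+yS)\text{ is big for all }0\leq y\leq q_i.
\end{equation}
We drop the index $i$ when possible, and consider three cases:
\begin{enumerate}[\normalfont (I)]
\item $Z=X$ and $M=N$;
\item $Z=\PP_X(\OO\oplus\OO(S))$ and $M=N+q\xi$;
\item $Z=\PP_{X\times X}(\OO(S_1)\oplus\OO(S_2))$ and $M=N_1+N_2+q\xi$,
\end{enumerate}
where the indices $1,2$ denote pullbacks from the two factors. Write $(X_*,L_*)$ for $(X,L)$ in cases (I) and (II), and for $(X\times X,L_1+L_2)$ in case (III). Let $\Sigma$ be zero in case (I), and the sum of the two distinguished sections otherwise. Then $(Z,\Sigma)$ is plt and $K_Z+\Sigma\sim_\Q0$.

For $h$ sufficiently divisible, the space $H^0(Z,hM)$ in cases (II) and (III) is, respectively,
\begin{equation}\label{eq:weights}
\bigoplus_{j=0}^{hq}H^0(hN+jS)\quad\text{and}\quad\bigoplus_{j=0}^{hq}H^0(hN+jS)\otimes H^0\big(hN+(hq-j)S\big).
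\end{equation}
The divisors $N+yS$ with $0\leq y\leq q$ have volume at least $1$, so $\vol(M)\to\infty$ in these two cases. By \eqref{eq:weights} and \cite[Corollary 1.1.9]{BCHM}, the section ring of $M$ is finitely generated. The summands with $j=0$ and $j=hq$ show that the map to the ample model of $M$ contracts no component of $\Sigma$, so the induced pair on that model is plt.

In each of the three cases, let $W$ be a small $\Q$-factorialisation of the ample model. Let $P$, $\Sigma_W$ and $L_W$ be the pushforwards of $M$, $\Sigma$ and $L_*$ to $W$. Then $P$ is big and semiample, $K_W+\Sigma_W\sim_\Q0$, and $P-vL_W$ is pseudoeffective.

\medskip

\emph{Step 5.}
Suppose that in one of the three cases $\tau(P)\to\infty$ and $\varepsilon(P)$ is bounded along a subsequence. Let $V\subseteq W$ and $b\to\infty$ be given by Theorem \ref{thm:tools}(a), and let $\widetilde V$ be a sufficiently high resolution of $V$. In this step we prove that, for large $i$,
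\begin{equation}\label{eq:notbig}
\begin{gathered}
\text{if $\widetilde V\to X_*$ is generically finite onto its image,}\\
\text{then $K_{\widetilde V}+L_*$ is not big.}
\end{gathered}
\end{equation}

Consider the linear system spanned by suitable multiples of the divisors in Theorem \ref{thm:tools}(a). Taking its log canonical threshold at the generic point of $V$, we find $0\leq\Theta\sim_\Q\lambda P$, with $\lambda\leq(\dim W)/b\to0$, such that $V$ is a log canonical centre of $(W,\Sigma_W+\Theta)$. Subadjunction \cite[Theorem 1.2]{FH23} on the normalisation $V^\nu$ gives
$$\lambda P|_{V^\nu}\sim_\R K_{V^\nu}+B+J,$$
where $B\geq0$ is the discriminant and $J$ is the pushforward of a nef divisor. Since $K_{\widetilde V}$ is pseudoeffective and $P^s\cdot V$ is bounded, we get
\begin{equation}\label{eq:small}
K_{\widetilde V}\cdot P^{s-1}\to0,\qquad B\cdot P^{s-1}\to0,\qquad L_W\cdot P^{s-1}\cdot V\to0.
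\end{equation}

We first show that
\begin{equation}\label{eq:round1}
\lceil L_W|_{V^\nu}\rceil\leq L_W|_{V^\nu}+2B;
\end{equation}
similar integrality arguments appear in \cite{Bir23}. Let $Q$ be a prime divisor on $V^\nu$ with $\mult_QB<\frac12$. Take a dlt blowup $W'$ of $(W,\Sigma_W+\Theta)$ which contains a log canonical place $T$ with centre $V$, and let $Q'$ be a prime divisor on $T$ dominating $Q$. Let $e$ be the multiplicity of $Q'$ over $Q$, and let $c$ be its coefficient in the different. By the definition of the discriminant, $1-\mult_QB\leq(1-c)/e$. Thus $e=1$ and $c<\frac12$. It follows that $W'$ is smooth at the generic point of $Q'$, and that no exceptional divisor other than $T$ contains $Q'$. As $V\not\subseteq\Supp L_W$, the pullback of $L_W$ is Cartier there. So $L_W|_{V^\nu}$ is integral at $Q$, which proves \eqref{eq:round1}.

Next we find a divisor $0\leq R\sim_\Q K_{\widetilde V}$ and a constant $c'$, independent of $i$, such that
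\begin{equation}\label{eq:round2}
L_*|_{\widetilde V}\leq\lceil L_W|_{\widetilde V}\rceil+c'R.
\end{equation}
Choose over $k$ a log resolution $Y'$ of $(X_*,N_\sigma(L_*))$ and a normal birational model $Z'$ dominating $Z$ and $W$, such that $Z'\to Y'$ is equidimensional. Let $N'$ be the negative part of the pullback of $L_*$ to $Y'$. Property (c) in Section \ref{sec:prelim} gives $\ord_E(L_*-L_W)\leq\sigma_E(L_*)$ for each prime divisor $E$ on $Z'$. By equidimensionality, $L_*-L_W\leq N'$ on $Z'$.

Let $N''$ be the part of $N'$ which is not exceptional over $X_*$. Its coefficients are less than $1$ by \eqref{eq:floor}. The ratios $\sigma_E(L_*)/a_{X_*}(E)$ are bounded, and $a_{X_*}(E)\geq1+\frac1r$ for exceptional $E$. Hence $N'\leq N''+c''K_{Y'/X_*}$ with $c''$ independent of $i$. Apply \eqref{eq:ram} with $\Lambda=\Supp N''$, and set $R=K_{Y'/X_*}|_{\widetilde V}+R_{\widetilde V}$. The nonzero coefficients of $R$ are at least $\frac1r$, so \eqref{eq:round2} holds along the components of $R$ with $c'=c''+r+1$. Along any other prime divisor, $L_*|_{\widetilde V}$ is integral and $N'|_{\widetilde V}$ has coefficient less than $1$, so \eqref{eq:round2} holds there too.

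By \eqref{eq:small}, \eqref{eq:round1} and \eqref{eq:round2} we have $(K_{\widetilde V}+rL_*)\cdot P^{s-1}\leq o(1)\,P^s\cdot V$; note that each of the three quantities in \eqref{eq:small} is at most $\max\{\lambda,1/v\}P^s\cdot V$. The Khovanskii--Teissier inequality gives $\vol(K_{\widetilde V}+rL_*)\to0$, and \eqref{eq:notbig} follows from Theorem \ref{thm:tools}(c).

\medskip

\emph{Step 6.}
In case (I) we have $\varepsilon(P)\leq2$, and \eqref{eq:notbig} contradicts (i). Therefore there is a constant $c_0$ such that
\begin{equation}\label{eq:tau}
\mult_xG\leq c_0\quad\text{for all $i$, all $G\in|N_i|_\Q$ and very general $x\in X$}.
\end{equation}
In particular, $\vol(N_i)$ is bounded.

We now show that $\varepsilon(P)\to\infty$ in case (II). Otherwise Step 5 applies, and we regard $V$ as a subvariety of $Z$. Some nonzero section $f$ of $hM$ vanishes along $V$ to order at least $hb$. If $V$ is a union of fibres of $Z\to X$, then each component of $f$ in \eqref{eq:weights} vanishes to that order along the image of $V$. This contradicts \eqref{eq:twice} and \eqref{eq:tau}.

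So, by \eqref{eq:notbig} and (i), $V$ is a prime divisor of some degree $e\geq1$ over $X$. The two extreme coefficients of its equation define effective integral divisors $G_0$ and $G_\infty$ on $X$ with $G_0-G_\infty\sim eS$. The top nonzero component of $f$ vanishes along $hbG_0$; compare \cite[Lemma 3.3]{HJL26}. Thus $2N-bG_0$ is pseudoeffective by \eqref{eq:twice}, and
$$\vol(G_0+S)\leq(2/b+r/v)^n\vol(N)\to0.$$
By Theorem \ref{thm:tools}(c) on $Y$, the divisor $G_0+S$ is not big for large $i$. Then $\nu(G_0)=0$ by (ii), and hence $\nu(L)=0$, a contradiction.

\medskip

\emph{Step 7.}
Finally, consider case (III). Here $\varepsilon(P)$ is bounded by Theorem \ref{thm:tools}(b), \eqref{eq:twice} and \eqref{eq:tau}, so Step 5 applies.

Let $e$ be the dimension of the image of $V$ under one of the two projections to $X$. Let $P'$ be the pullback, by this projection, of the semiample divisor from case (I). Then $P-P'$ is pseudoeffective on a common resolution. A very general fibre of the projection $Z\to X$ is the variety from case (II), and by \eqref{eq:weights} the system $|hM|$ restricts to the complete system on it. Hence
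$$P^s\cdot V\geq P^{s-e}\cdot(P')^e\cdot\widetilde V\geq\varepsilon_{\mathrm{II}}^{s-e},$$
where $\varepsilon_{\mathrm{II}}\to\infty$ is the Seshadri constant from case (II). So $e=s$ for large $i$. Both projections $\widetilde V\to X$ are therefore generically finite onto their images. By \eqref{eq:notbig}, (i) and (ii), we get $\dim V=n$ and $\nu(K_{\widetilde V})=0$.

Let $U$ be a minimal model of $\widetilde V$. The ramification divisors of both projections are contracted on $U$, so they are uniruled. Since $X$ is not uniruled, the branch divisors are not moving, that is, they are defined over $k$. Thus the two projections are birational to finite covers $U_1\to X$ and $U_2\to X$ defined over $k$, and $V$ induces a birational map $U_1\dashrightarrow U_2$ whose graph is moving. Varying this graph in its covering family gives a connected family of birational self-maps of $U$ which contains the identity and has a dense orbit. By \cite{Han87} this family lies in the abelian variety $\mathrm{Aut}^0(U)$. Hence $U$ is an abelian variety.

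Pseudoeffective $\Q$-divisors on $U$ are num-effective, so $L_1+b'K_{\widetilde V}\equiv G\geq0$ on $\widetilde V$ for some $b'>0$. By \eqref{eq:notbig} and (ii) we have $\nu(K_{\widetilde V}+G)=0$. Thus $\nu(L)=0$, and this contradiction finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Let $X$ be a $\Q$-factorial klt variety. We call a divisor $\Gamma\geq0$ on $X$ \emph{admissible} if $K_X+\Gamma$ is pseudoeffective and
$$\ord_E\Gamma<a_X(E)+\sigma_E(K_X+\Gamma)\quad\text{for all prime divisors $E$ over $X$}.$$

\begin{pro}\label{pro:admissible}
Let $\Gamma$ be admissible, and let $\F$ be a foliation on $X$.
\begin{enumerate}[\normalfont (a)]
\item The divisor $K_X+\Gamma$ has a good model.
\item The divisor $K_\F+\Gamma$ is pseudoeffective, and for all $E$ over $X$,
$$\sigma_E(K_\F+\Gamma)+a_\F(E)\leq\sigma_E(K_X+\Gamma)+a_X(E).$$
\end{enumerate}
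\end{pro}

\begin{proof}
Set $H=K_X+\Gamma$, and let $p\colon Y\to X$ be a log resolution of $(X,\Gamma+N_\sigma(H))$. Write
$$K_Y+\Gamma_Y=p^*H=P+N,\quad\text{where }N=N_\sigma(p^*H).$$
Let $\Gamma'$ be the positive part of the divisor $\Gamma_Y-N$, taken coefficientwise. By admissibility $(Y,\Gamma')$ is klt, and $K_Y+\Gamma'\geq P$.

For (a), set $\Gamma''=\Gamma'+\delta(N+\Ex(p))$ with $\delta>0$ small. Then $(Y,\Gamma'')$ is klt and $K_Y+\Gamma''=P+S$, where $S\geq0$ has the same support as
$$N+\Ex(p)=N_\sigma\big(P+N+\Ex(p)\big).$$
For small $\delta'>0$ we therefore have $N_\sigma(P+\delta'S)=\delta'S$, and convexity gives $N_\sigma(P+S)=S$. By Theorem \ref{thm:good} there is a good model $Y\dashrightarrow X'$ of $K_Y+\Gamma''$, which contracts exactly the components of $S$. So $X\dashrightarrow X'$ is a birational contraction which contracts exactly the components of $N_\sigma(H)$, and the pushforward $H'$ of $H$ is semiample. On a common resolution, the difference of the pullbacks of $H$ and $H'$ pushes forward to $N_\sigma(H)$ on $X$. It is effective by the negativity lemma, which proves (a).

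For (b), we may assume that $E$ lies on $Y$. The divisor $K_{\F_Y}+\Gamma'$ is pseudoeffective by Theorem \ref{thm:CP}, and its pushforward is at most $K_\F+\Gamma$. Theorem \ref{thm:negative} gives
\begin{align*}
\pi_E(K_\F+\Gamma)&\geq\pi_E(K_{\F_Y}+\Gamma')\\
&\geq\pi_E(K_Y+\Gamma')+\mult_E(K_{\F_Y}-K_Y)+\iota(E)-1\\
&\geq\pi_E(H)+\ord_E(K_\F-K_X)+a_\F(E)-a_X(E).
\end{align*}
This is the required inequality.
\end{proof}

In the next lemma it is important that the equivalence is linear and not only numerical.

\begin{lem}\label{lem:effective}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair with $K_X+\Delta$ pseudoeffective, and let $\F$ be a foliation on $X$. Then for $b\gg0$ the divisor $K_\F+\Delta_\F+b(K_X+\Delta)$ is $\R$-linearly equivalent to an effective divisor.
\end{lem}

\begin{proof}
By Theorem \ref{thm:good}, $K_X+\Delta$ is $\R$-linearly equivalent to an effective divisor. Hence $\Delta$ is a convex combination of rational klt boundaries with the same property, and we may assume that $\Delta$ is rational. The divisors contracted by a good model lie in the support of every member of $|K_X+\Delta|_\Q$. So we may pass to that model, and assume that $K_X+\Delta$ is the pullback of an ample divisor by a fibration $f\colon X\to Z$. Set $L=K_\F+\Delta_\F$, and let $V$ be a very general fibre of $f$. It suffices to show that $\kappa(L|_V)\geq0$.

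By \cite[Theorem 0.1]{Amb05}, applied repeatedly, there is a finite \'etale cover $V'\times A\to V$, where $A$ is an abelian variety, $h^1(V',\OO_{V'})=0$, and $V'$ carries a rational klt boundary with torsion adjoint divisor. The pullback of $L$ is $\Q$-linearly equivalent to the sum of the pullbacks of divisors $L'$ on $V'$ and $L_A$ on $A$. The divisor $L'$ is pseudoeffective by Theorem \ref{thm:CP}. Theorem \ref{thm:CY} and the vanishing of $h^1(V',\OO_{V'})$ give $\kappa(L')\geq0$.

For a general point $x\in V'$, the map $j\colon\{x\}\times A\to X$ lands in the locus where $X$ and $f$ are smooth, and $j^*T_X$ is an extension of two trivial bundles. So every exterior power of $j^*T_X$ has a filtration with trivial quotients. If $\F$ has rank $r$, it defines a nonzero section of $\bigwedge^rj^*T_X\otimes j^*\OO_X(K_\F)$. Hence $j^*\OO_X(K_\F)$ has a nonzero section. Since $j^*\Delta_\F\geq0$, we get $\kappa(L_A)\geq0$, and therefore $\kappa(L|_V)\geq0$.
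\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:good} we may assume that $t>0$. Passing to a small $\Q$-factorialisation, we may assume that $X$ is $\Q$-factorial. Set
$$L=K_\F+\Delta_\F,\qquad B=(1-t)\Delta+t\Delta_\F,\qquad\lambda=\frac t{1-t},$$
and $D=K_t/(1-t)=K_X+\Delta+\lambda L$. The divisors $L$ and $D$ are pseudoeffective by Theorem \ref{thm:CP}. Since $a_t\geq(1-t/t_\F)a_0$ and $(X,\Delta)$ is klt, there is $\delta>0$ such that for all $E$,
\begin{equation}\label{eq:margin}
a_t(E)=(1-t)a_X(E)+ta_\F(E)-\ord_EB\geq2\delta a_X(E).
\end{equation}

\medskip

\emph{Step 1.}
In this step we show that for all prime divisors $E$ over $X$,
\begin{equation}\label{eq:key}
\sigma_E(D-K_X)\leq(1-2\delta)a_X(E)+\sigma_E(D).
\end{equation}

Fix an ample divisor $A$ and write $D_u=D+uA$. Let $\mathcal U$ be the set of $u>0$ such that $D_u\sim_\R K_X+\Gamma$ for some admissible $\Gamma$. It contains all large $u$, since then $D_u-K_X$ is ample.

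Let $u\in\mathcal U$, with $\Gamma$ as above. We have $D_{tu}=K_t+tD_u$, so
$$D_{tu}-K_X\sim_\R t(K_\F+\Gamma)+B.$$
By Proposition \ref{pro:admissible}(b) and \eqref{eq:margin},
\begin{align*}
\sigma_E(D_{tu}-K_X)&\leq t\big(\sigma_E(D_u)+a_X(E)-a_\F(E)\big)+\ord_EB\\
&\leq(1-2\delta)a_X(E)+t\sigma_E(D_u).
\end{align*}
For $tu<w\leq u$, the divisor $D_w-K_X$ is therefore big, and
\begin{equation}\label{eq:iterate}
\sigma_E(D_w-K_X)\leq(1-2\delta)a_X(E)+\sigma_E(D_w).
\end{equation}
Lemma \ref{lem:approx} now gives $w\in\mathcal U$. As $t<1$, iterating shows that \eqref{eq:iterate} holds for every $w>0$. Letting $w\to0$ proves \eqref{eq:key}.

\medskip

\emph{Step 2.}
Next we check that Lemma \ref{lem:approx} applies to
$$C=2D-K_X=(K_X+\Delta)+2\lambda L+\Delta.$$
By Theorem \ref{thm:good} and Lemma \ref{lem:effective} there are $b>0$ and effective divisors
$$G_1\sim_\R K_X+\Delta\quad\text{and}\quad G_2\sim_\R L+b(K_X+\Delta).$$
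For small $\delta_1>0$, the divisor $R=G_1+\delta_1(G_2+\Delta)$ is $\R$-linearly equivalent to the adjoint divisor of a klt pair, so it has a good model. Let $g\colon W\to Z$ be a prepared model of the associated fibration, with a birational morphism $p\colon W\to X$. Then $\nu(p^*R|_U)=0$ for a very general fibre $U$, and $p^*R-g^*H$ is pseudoeffective for some big divisor $H$ on $Z$.

The divisor $p^*C$ is $\R$-linearly equivalent to a linear combination $C'$ of $p^*G_1$, $p^*G_2$ and $p^*\Delta$, and $\Supp C'\subseteq\Supp p^*R$. Lemma \ref{lem:fibration} gives
$$C'=g^*C_Z+N\quad\text{with}\quad0\leq N\leq N_\sigma(C').$$
Since $K_X+\Delta$, $L$ and $\Delta$ are pseudoeffective, so is $C-\delta_2R$ for small $\delta_2>0$. Lemma \ref{lem:fibration}, applied to $C'-\delta_2g^*H$, shows that $C_Z-\delta_2H$ is pseudoeffective. Hence $C_Z$ is big.

\medskip

\emph{Step 3.}
By Step 2, Lemma \ref{lem:approx} and \eqref{eq:key}, there is $0\leq\Gamma\sim_\R2D-K_X$ such that for all $E$,
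$$\ord_E\Gamma\leq\sigma_E(D-K_X)+\sigma_E(D)+\delta a_X(E)<a_X(E)+\sigma_E(2D).$$
So $\Gamma$ is admissible. By Proposition \ref{pro:admissible}(a), the divisor $2D$ has a good model, and hence so does $K_t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
The divisor $K_X$ is pseudoeffective by \cite{BDPP}, and $t_\F=1$. Apply Theorem \ref{thm:main} with $\Delta=0$ and $t=\lambda/(1+\lambda)$. A rational divisor with a good model has a finitely generated section ring.
\end{proof}

\section{On the hypotheses}\label{sec:examples}

Three classical foliations show the limits of Theorem \ref{thm:main}. Each of them is regular or has reduced singularities, and $t_\F=1$ in each case.

\begin{exa}
The value $t=t_\F$ has to be excluded. Let $X$ be a smooth compact irreducible quotient of the bidisc, let $\Delta=0$, and let $\F$ be one of the two natural foliations. Then $K_X$ is ample, whereas $K_\F$ is nef with $\kappa(K_\F)=-\infty$; see \cite[Chapter 9]{Bru15}.
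\end{exa}

\begin{exa}
The theorem does not extend to log canonical pairs. Let $X$ be the minimal resolution of the cusps of a Hilbert modular surface with neat level structure. Let $\Delta$ be the reduced cusp divisor, and let $\F$ be a Hilbert modular foliation. Then $\Delta_\F=0$, and both $K_X+\Delta$ and $K_\F$ are nef. On a connected component of $\Delta$, the first is trivial, and the second is numerically trivial but not torsion \cite[Theorem IV.2.2]{McQ08}. So $K_t$ is nef but not semiample for every rational $0<t<1$.
\end{exa}

In this example $K_t$ is big. We have not been able to decide whether $\kappa(K_t)=\nu(K_t)$ always holds for log canonical pairs with rational boundary, $K_X+\Delta$ pseudoeffective and $t<t_\F$ rational.

\begin{exa}
It is not enough to assume that $K_t$ is pseudoeffective, even for the class of varieties considered in \cite{Laz19}. Let $Y\to C$ be a Kuga family of abelian surfaces over a compact quaternionic Shimura curve. The bundle $\Omega_Y$ is nef, being an extension of pullbacks of the Hodge bundle and of $\omega_C$. Moreover, $Y$ is a quotient of $\mathbb H\times\C^2\subseteq\PP^3$ by projective transformations \cite{JR04}.

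The lines in $\PP^3$ define a regular foliation $\F$ of rank one on the bundle $X=\PP(\Omega_Y)$ of tangent directions, and $K_\F$ is the tautological class $\xi$. Taking $\Delta=0$, the divisor
$$K_t=(4t-3)\xi+2(1-t)K_Y$$
is nef for $t\geq\frac34$. On the fibre $X_c$ over $c\in C$, the class $\xi$ is represented by the divisor of directions tangent to $Y_c$. Its complement is the universal vector extension of $Y_c$, which has only constant regular functions \cite{Bri09}. Thus $\kappa(\xi|_{X_c})=0$ and $\xi|_{X_c}\not\equiv0$, so $K_t$ is not semiample for $\frac34<t<1$.
\end{exa}

\end{document}
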